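\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\epsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Energy Identity for Polyharmonic Maps}
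\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u_i:\Omega\subseteq\R^n\to N$ be polyharmonic maps of order $k$ into a closed manifold, with $n>2k$ and $\int|\nabla^ku_i|^2\le\Lambda$. Along a subsequence the energy measures converge to $|\nabla^ku|^2dx+\nu$. We prove that $\nu$ is $n-2k$ rectifiable, and that at almost every point its density is the sum of the energies of finitely many bubbles $\R^{2k}\to N$. This holds for stationary biharmonic maps, and for smooth polyharmonic maps of every order, with no condition on the target or on the dimension.

For general $k\ge3$ and $n$ no monotonicity formula is known, and we do not use one. We prove an $\eps$-regularity theorem without it, by blowing up at a ball of least energy density. The main estimate for the energy identity is a Dini bound, over all the scales of an annular region, for the variation of the normalized energy.
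\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a closed smooth submanifold $N\subseteq\R^Q$, an integer $k\ge1$, and an open set $\Omega\subseteq\R^n$ with $n>2k$. A polyharmonic map of order $k$ is a critical point of
\begin{align}
E[u]=\int|\nabla^ku|^2
\end{align}
among maps $u:\Omega\to N$. The case $k=1$ gives harmonic maps and $k=2$ gives extrinsic biharmonic maps. We call $u$ \emph{admissible} if it is a smooth polyharmonic map, or if $k\le2$ and $u$ is a stationary one in the sense of Section \ref{ss:equations}.

The energy is scale invariant in dimension $2k$, so it can concentrate along sets of dimension
\[
m\equiv n-2k\,.
\]
If $u_i$ are admissible maps of bounded energy, then after passing to a subsequence
\begin{align}\label{e:defect}
u_i\rightharpoonup u\ \text{ in }H^k_\loc\,,\qquad |\nabla^ku_i|^2dx\to|\nabla^ku|^2dx+\nu\,,
\end{align}
where $\nu\ge0$ is the defect measure. Our aim is to compute $\nu$ from the following objects.

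\begin{definition}\label{d:bubble}
Let $u_i$ be as in \eqref{e:defect} and let $L\subseteq\R^n$ be an $m$-dimensional subspace.
\begin{enumerate}
\item A bubble is a smooth nonconstant polyharmonic map $b:L^\perp\cong\R^{2k}\to N$ with finite energy $E[b]=\int_{L^\perp}|\nabla^kb|^2$.
\item It is a bubble at $x$ if there are $x_i\to x$ and $\lambda_i\to0$ such that, along a subsequence, $u_i(x_i+\lambda_i\,\cdot)\rightharpoonup b\circ\pi_{L^\perp}$ in $H^k_\loc(\R^n)$.
\item Two bubbles given by $(x_i,\lambda_i)$ and $(x_i',\lambda_i')$ along the same subsequence are distinct if $\frac{\lambda_i}{\lambda_i'}+\frac{\lambda_i'}{\lambda_i}+\frac{|\pi_{L^\perp}(x_i-x_i')|}{\lambda_i+\lambda_i'}\to\infty$.
\end{enumerate}
\end{definition}

The energy identity asserts that the density of $\nu$ is a sum of energies of distinct bubbles. In the critical dimension $n=2k$ it is known: see Wang and Zheng \cite{WZ} and Laurain and Rivi\`ere \cite{LaR} for $k=2$, and Ai and Yin \cite{AY} for all $k$.

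Above the critical dimension the problem is best understood for second order equations. For harmonic maps, Lin \cite{Lin} proved that $\nu$ is rectifiable, and Lin and Rivi\`ere \cite{LR} proved the identity for sphere targets. Naber and Valtorta proved it for Yang--Mills connections in \cite{NV1}, and for harmonic maps into general targets in \cite{NV2}. The recent preprints \cite{H1,H2} establish a $W^{2,1}$ bound for stationary harmonic maps, which also implies it.

For stationary biharmonic maps there is a monotonicity formula \cite{CWY,An} and a partial regularity theory \cite{CWY,Wa,St}, and Scheven \cite{Sc} studied the defect measure. Guo, Wang and Xiang \cite{GWX} have adapted the method of \cite{LR} to sphere targets. To our knowledge the identity has been open for general targets.

For $k\ge3$ even the first step of the theory has been missing, as is pointed out in \cite{AY}. A monotonicity formula is known for $k=3$ in a bounded range of dimensions \cite{Bl}, and the regularity theorem of Angelsberg and Pumberger \cite{AP} assumes more than an energy bound.

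\subsection{Main Result for a Single Map}

We measure a map on a ball by the scale invariant quantity
\begin{align}
\theta_u(x,r)\equiv\sum_{j=1}^kr^{2j-n}\int_{B_r(x)}|\nabla^ju|^2\,.
\end{align}
Our first theorem says that smallness at one scale suffices for regularity. It is known for $k\le2$, where it rests on monotonicity.

\begin{theorem}[$\eps$-Regularity]\label{t:eps}
There are $\eps_0,c_0>0$, depending only on $n,k,N$, such that if $u$ is admissible on $B_r(x)$ and $\theta_u(x,r)<\eps_0$, then $u$ is smooth on $B_{c_0r}(x)$ and
\begin{align}
\sup_{B_{c_0r}(x)}r^{2j}|\nabla^ju|^2\le C(n,k,N,j)\,\theta_u(x,r)\qquad\text{for all }j\ge1\,.
\end{align}
\end{theorem}

\subsection{Main Result for Weak Limits}

\begin{theorem}[Energy Identity]\label{t:main}
Let $u_i:\Omega\to N$ be admissible with $\sup_i\int_\Omega|\nabla^ku_i|^2<\infty$. After passing to a subsequence, \eqref{e:defect} holds and there is a relatively closed $m$-rectifiable set $\Sigma\subseteq\Omega$ of locally finite $\cH^m$ measure such that:
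\begin{enumerate}
\item $u_i\to u$ smoothly on compact subsets of $\Omega\setminus\Sigma$, and $\nu=e(x)\,\cH^m|_\Sigma$.
\item For $\cH^m$-a.e. $x\in\Sigma$ there are distinct bubbles $b_1,\dots,b_J$ at $x$, with $L=T_x\Sigma$ and $1\le J\le C(n,k,N)\,e(x)$, such that
\begin{align}
e(x)=\sum_{j=1}^JE[b_j]\,.
\end{align}
\end{enumerate}
\end{theorem}

\begin{remark}
For $k\ge3$ the maps $u_i$ are assumed to be smooth. We do not prove partial regularity for weak stationary maps of order $k\ge3$, and we do not prove an $L^1$ bound on $\nabla^{2k}u$. For $k=1$ the argument gives another proof of the energy identity of \cite{NV2} on Euclidean domains.
\end{remark}

\subsection{Outline of Proofs and Techniques}

The plan is that of Naber and Valtorta \cite{NV1}. Near a typical point of $\Sigma$, the scales between the macroscopic one and that of the outermost bubble form an \emph{annular region}. There the solution is almost trivial away from an almost flat $m$-dimensional core, but the number of scales is unbounded. The key idea of \cite{NV1} is to treat the whole region at once. One proves an inequality relating neighboring scales, integrates it along the core, and obtains a Dini estimate whose size does not depend on the number of scales. The identity is then read off on a typical normal slice.

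In \cite{NV1} the inequality is a superconvexity estimate, which works because the relevant linear modes all grow or decay at a polynomial rate. Here one mode does not, namely $\log|z|$ on $\R^{2k}$. For harmonic maps this mode is treated by the Pohozaev identity, as in \cite{DT} for surfaces and in \cite{NV2} along a specially constructed submanifold. We also follow \cite{NV2} in separating the tangential, angular and radial parts of the energy.

Our inequality is Proposition \ref{p:local}. We dilate a tube of length $Kr$ and radius about $r$ in the directions normal to an affine plane. For every $k$, the logarithmic mode and the tangential energy inside the core enter the first variation with the same sign. What remains is a factor $K^{-2}$ times the energy at nearby scales, together with a tangential term and the distance of the core from the plane. The last of these is summable over scales by Dorronsoro's theorem \cite{Do}. Taking $K$ large gives the Dini estimate of Theorem \ref{t:annular}.

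Monotonicity is normally needed in two more places. The first is $\eps$-regularity. If Theorem \ref{t:eps} fails, we blow up at a ball of nearly least density among those which contain a definite concentration at some smaller scale. This choice gives the normalized defect measure a lower density bound, and a slicing argument in the spirit of \cite{Lin} then gives a contradiction. The second is the existence of the density of $\nu$. We show in Section \ref{s:defect} that the error in the monotonicity formula is integrable at $\nu$-almost every point.

\section{Preliminaries}

Unless indicated otherwise, constants $C,c$ depend only on $n,k,N$. We fix a smooth nonincreasing $\psi:[0,\infty)\to[0,1]$ with $\psi=1$ on $[0,\frac12]$ and $\psi=0$ on $[1,\infty)$, and put $c_\psi=\int_{\R^m}\psi(|y|)dy$. Given an $m$-plane $L$ we write $x=(y,z)\in L\times L^\perp$. Balls in the two factors are $B^m_r$ and $B^\perp_r$, and $\nabla_L$ is the gradient along $L$.

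\subsection{The Equations}\label{ss:equations}

Let $P(p)$ be the orthogonal projection onto $T_pN$, extended smoothly to $p\in\R^Q$. A map $u\in H^k_\loc(\Omega;N)$ is weakly polyharmonic if
\begin{align}\label{e:weak}
\int\langle\nabla^ku,\nabla^k(P(u)\varphi)\rangle=0\qquad\text{for all }\varphi\in C^\infty_c(\Omega;\R^Q)\,.
\end{align}
It is stationary if in addition, for all $X\in C_c^\infty(\Omega;\R^n)$,
\begin{align}\label{e:stat}
\delta E_u(X)\equiv\int|\nabla^ku|^2\dv X-2\big\langle\nabla^ku,[\nabla^k,X\cdot\nabla]u\big\rangle=0\,.
\end{align}
Smooth solutions are stationary, because $\delta E_u(X)=-2\int\langle\nabla^ku,\nabla^k(X\cdot\nabla u)\rangle$. For $k=2$ the energy $\int|\Delta u|^2$ has the same first variations. With $S_{ab}(u)=\langle\nabla^{k-1}\partial_au,\nabla^{k-1}\partial_bu\rangle$, the Leibniz rule gives
\begin{align}\label{e:stress}
\delta E_u(X)=\int\big(|\nabla^ku|^2\delta_{ab}-2kS_{ab}\big)\partial_aX^b+\sum_{j=1}^{k-1}\nabla^{k+1-j}X*\nabla^ku*\nabla^ju\,,
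\end{align}
where $*$ denotes contractions with constant coefficients.

For smooth solutions we have $P(u)\Delta^ku=0$. Differentiating $(I-P(u))\nabla u=0$ shows that
\begin{align}\label{e:pde}
\Delta^ku=\sum B(u)[\nabla^{j_1}u,\dots,\nabla^{j_l}u]\,,\qquad l\ge2\,,\quad j_s\ge1\,,\quad\textstyle\sum j_s=2k\,,
\end{align}
a finite sum with smooth multilinear coefficients.

Since $N$ is compact, the Gagliardo--Nirenberg inequalities give $\nabla^ju\in L^{2k/j}_\loc$, and $\|P(u)-P(c)\|_{H^k(B)}\le C(B)\|u-c\|_{H^k(B)}$ for $c\in N$ and any ball $B$. By H\"older's inequality,
\begin{align}\label{e:holder}
\theta_u(x,r)\le C\sum_{j=1}^k\Big(r^{-m}\int_{B_r(x)}|\nabla^ju|^{2k/j}\Big)^{j/k}\,.
\end{align}
In particular $\theta_u(x,r)\to0$ as $r\to0$ for $\cH^m$-a.e. $x$.

We will quote the following results.
\begin{enumerate}
\item[(Q1)] \cite{Be,Wa,St} If $k\le2$, $u$ is stationary on $B_r(x)$ and $\theta_u(x,r)\le c$, then $u$ is smooth on $B_{cr}(x)$. (The term $r^{4-n}\int|\nabla u|^4$ in \cite{St} is at most $C\theta_u$.)
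\item[(Q2)] \cite{GS} A weakly polyharmonic map in $H^k_\loc(\R^{2k};N)$ is smooth.
\item[(Q3)] \cite{Do} If $H\in H^1(\R^m)$, then $\int\int_0^\infty\inf_{\ell\text{ affine}}s^{-m-2}\int_{B_s(y)}|H-\ell|^2\,\frac{ds}s\,dy\le C\int|\nabla H|^2$.
\item[(Q4)] \cite{Fe,SW} Let $I_\alpha$ be the Riesz potential and $2<q\le n/\alpha$. If $(R^{-n}\int_{B_R}W^q)^{1/q}\le MR^{-\alpha}$ for all balls $B_R$, then $\|W\,I_\alpha g\|_{L^2}\le C(n,\alpha,q)M\|g\|_{L^2}$.
\end{enumerate}

\subsection{The Regularity Scale}

Let $r_u(x)$ be the supremum of those $r$ for which $u$ is smooth on $B_r(x)$ with $|\nabla^ju|\le r^{-j}$ there for $1\le j\le2k-1$. It is $0$ if there is no such $r$. The function $r_u$ is $1$-Lipschitz.

\begin{lemma}\label{l:linear}
If $u$ is polyharmonic and $r_u(x)\ge r$, then for all $j\ge1$ and $\xi\in\R^n$,
\[
\sup_{B_{r/2}(x)}r^{2j}|\nabla^{j-1}\partial_\xi u|^2\le C(j)\,r^{2-n}\int_{B_r(x)}|\partial_\xi u|^2\,.
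\]
\end{lemma}
\begin{proof}
Take $r=1$. By \eqref{e:pde} and elliptic regularity all derivatives of $u$ are bounded on $B_{3/4}(x)$. Thus $\partial_\xi u$ solves a linear system with principal part $\Delta^k$ and with uniformly smooth coefficients. Apply the interior estimates for this system.
\end{proof}

\begin{lemma}\label{l:morrey}
There is $\eps_1>0$ with the following property. If $u$ is smooth and polyharmonic near $\overline{B_r(x)}$, and $\theta_u(x',s)<\eps_1$ whenever $B_s(x')\subseteq B_r(x)$, then $r_u(x)\ge r/8$.
\end{lemma}
\begin{proof}
Let $D=\max_{j\le2k-1}|\nabla^ju|^{1/j}$, and let $x'$ maximize $(r-|x'-x|)D(x')$. If the maximum is less than $4$ we are done. Otherwise $D\le1/s$ on $B_s(x')$, where $s=1/(2D(x'))$. Then $r_u(x')\ge s$, and Lemma \ref{l:linear} gives $c\le\theta_u(x',s)$. This is impossible for $\eps_1$ small.
\end{proof}

\subsection{Defect Measures and Flat Sequences}\label{ss:flat}

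Here $w_i$ is a bounded sequence in $H^k_\loc(U;\R^Q)$ satisfying \eqref{e:stat}. We allow general $\R^Q$-valued maps because \eqref{e:stat} is preserved by $w\mapsto aw+c$.

Along a subsequence $w_i\rightharpoonup w$, the derivatives of order less than $k$ converge strongly, and $S(w_i)dx\to S(w)dx+S^\nu$. The matrix valued measure $S^\nu$ is nonnegative and $\tr S^\nu=\nu$ is the defect measure. Put $A=I-2k\,dS^\nu/d\nu$, so that $A$ is symmetric, $A\le I$ and $\tr A=m$. By \eqref{e:stress},
\begin{align}\label{e:limit}
\delta E_w(X)+\int A_{ab}\,\partial_aX^b\,d\nu=0\,.
\end{align}
Define
\[
\Theta(x,r)\equiv r^{-m}\int\psi\Big(\frac{|x'-x|}r\Big)\big(|\nabla^kw|^2dx'+d\nu\big)\,.
\]
Taking $X(x')=\psi(|x'-x|/r)(x'-x)$ in \eqref{e:limit} gives
\begin{align}\label{e:mono}
|r\partial_r\Theta-\cR|\le C\cE\,,\qquad\cE(x,r)\equiv\sum_{j=1}^{k-1}r^{j-k-m}\int_{B_r(x)}|\nabla^kw||\nabla^jw|\,.
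\end{align}
Here $\cR\ge0$ is the integral of the radial component of $S(w)dx'+S^\nu$ against the weight $2kr^{-m-1}|x'-x||\psi'|$. This applies also to a single stationary map $u$, with $\nu=0$, and then
\begin{align}\label{e:radial}
0\le\cR(x,r)\le Cr^{-m-2}\int_{B_r(x)}\Big|\sum_a(x'-x)^a\,\nabla^{k-1}\partial_au\Big|^2dx'\,.
\end{align}

\begin{lemma}\label{l:invariant}
If $\nabla_Lw_i\to0$ in $H^{k-1}_\loc$, then $w$ and $\nu$ are invariant under translations along $L$.
\end{lemma}
\begin{proof}
For $\xi\in L$ and $X=\varphi\xi$, \eqref{e:stat} reads $\int|\nabla^kw_i|^2\partial_\xi\varphi=2\int\langle\nabla^kw_i,[\nabla^k,\varphi]\partial_\xi w_i\rangle$. The right side tends to $0$.
\end{proof}

\begin{definition}
A sequence $w_i$ on $B_{10}$ is \emph{flat} with respect to $L$, with density $e>0$, if
\[
|\nabla^kw_i|^2dx\to e\,\cH^m|_L\,,\qquad\int_{B_{10}}|\nabla^{k-1}\nabla_Lw_i|^2+\sum_{1\le j<k}\int_{B_{10}}|\nabla^jw_i|^2\to0\,.
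\]
\end{definition}

The rank argument in the next proof goes back to \cite{AS}.

\begin{lemma}\label{l:flat}
Let $x$ be a $\nu$-Lebesgue point of $A$. Assume that $\theta_w(x,r)\to0$ and $\Theta(x,r)\to c_\psi e\in(0,\infty)$ as $r\to0$. Then there is an $m$-plane $L$ such that $r^{-m}\nu(x+r\,\cdot)\to e\,\cH^m|_L$. If $r_i\to0$ slowly enough, then $w_i(x+r_i\,\cdot)$ is flat with density $e$.
\end{lemma}
\begin{proof}
Let $\sigma$ be a limit of the measures $r^{-m}\nu(x+r\,\cdot)$. By \eqref{e:limit} we have $\int A_{ab}(x)\partial_aX^b\,d\sigma=0$, so $\sigma$ is invariant along the range $L$ of $A(x)$. Since $A(x)\le I$ has trace $m$, we have $l=\dim L\ge m$. Write $\sigma=\cH^l\times\sigma'$. For all $r$,
\[
c_\psi e=r^{l-m}\int\bar\psi(|z|/r)\,d\sigma'(z)\,,\qquad\bar\psi(s)=\int_{\R^l}\psi\big(\sqrt{|y|^2+s^2}\big)dy\,.
\]
As $\bar\psi$ is nonincreasing with compact support, this forces $l=m$ and $\sigma'=e\delta_0$. It follows that $A(x)$ is the projection onto $L$. Hence the rescalings of $\tr_LS^\nu=\frac1{2k}(m-\tr_LA)\nu$ tend to zero. A diagonal argument gives the last assertion.
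\end{proof}

\subsection{Good Slices}\label{ss:slices}

For $w\in H^k(B_{10})$ and $y\in B_2^m$ put
\[
f(y)=\sum_{j=1}^k\int_{B_2^\perp}|\nabla^jw|^2(y,z)\,dz\,,\qquad t(y)=\sum_{j=1}^k\int_{B^\perp_2}|\nabla^{j-1}\nabla_Lw|^2(y,z)\,dz\,,
\]
and extend both by zero. In dimension $2k$, Hardy's inequality $\int|z-z_0|^{-2l}|v|^2\le C\|v\|_{H^l}^2$ holds for $l<k$. So for a.e. $y$ and all $|z_0|\le1$,
\begin{align}\label{e:hardy}
\sum_{j=1}^k\int_{B_2^\perp}\frac{|\nabla^jw|^2}{|z-z_0|^{2k-2j}}\,dz\le Cf(y)\,,\qquad\sum_{j=1}^k\int_{B_2^\perp}\frac{|\nabla^{j-1}\nabla_Lw|^2}{|z-z_0|^{2k-2j}}\,dz\le Ct(y)\,.
\end{align}

Let $w_i$ be flat with density $e$. Then $\int f_i\le Ce$ for large $i$, and $\int t_i\to0$. By the weak $L^1$ bound for the maximal function there are $\tau_i\to0$ and compact sets $G_i\subseteq B^m_{1/2}$, with $|G_i|\ge\frac12|B^m_{1/2}|$, on which the maximal functions of $f_i$ and $t_i$ are at most $Ce$ and $\tau_i$. By \eqref{e:hardy}, for $y\in G_i$, $|z|\le1$ and $r\le1$,
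\begin{align}\label{e:good}
\theta_{w_i}((y,z),r)\le Ce\,,\qquad\sum_{j=1}^kr^{2j-n}\int_{B_r(y,z)}|\nabla^{j-1}\nabla_Lw_i|^2\le C\tau_i\,.
\end{align}
Thus Lemma \ref{l:invariant} applies to any blow up centered on these slices. We are free to choose $G_i$ disjoint from a given null set.

\section{Proof of the $\eps$-Regularity Theorem}

Say that $x$ is \emph{marked at scale $\rho$} if $\theta_u(x,\rho)\ge\eps_1$. The main step is a lower bound at all larger scales.

\begin{proposition}\label{p:lower}
There is $\eta_0>0$ such that the following holds. If $u$ is smooth and polyharmonic near $\overline{B_r(x)}$, and $x$ is marked at some scale $\rho\le r$, then $\theta_u(x,r)\ge\eta_0$.
\end{proposition}

\begin{proof}
For a map $u$ which is smooth near a closed ball, let $\eta(u)$ be the infimum of $\theta_u(x,r)$ over the balls $B_r(x)$ inside it whose center is marked at some scale $\rho\le r$. By smoothness the marked scales are bounded below. Since $\theta_u(x,r)\ge(\rho/r)^n\theta_u(x,\rho)$, we have $\eta(u)>0$.

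Suppose that $\eta_i=\eta(u_i)\to0$ for some sequence. Then
\begin{align}\label{e:star}
\theta_{u_i}(x,r)\ge\eta_i\quad\text{whenever $x$ is marked at a scale }\rho\le r\,.
\end{align}
This property passes to restrictions and rescalings of $u_i$. We will use the following three times.

\medskip
\noindent{\bf Claim:} Let $u_i$ satisfy \eqref{e:star} on domains exhausting $U$, where $U$ is a ball or $\R^n$. Assume that $\eta_i^{-1/2}\nabla u_i$ is bounded in $H^{k-1}_\loc(U)$. Then there are $c_i\in N$ such that, along a subsequence, $v_i=\eta_i^{-1/2}(u_i-c_i)$ converges weakly to a smooth map $v$, with a defect measure $\nu$. A point $x$ lies in $\supp\nu$ if and only if it is a limit of points $x_i$ marked at scales $\rho_i\to0$. At such a point $\liminf_{r\to0}r^{-m}\nu(\overline{B_r(x)})\ge1$.

\medskip
By the Poincar\'e inequality we can choose $c_i\to c$ in $N$ so that $v_i$ is bounded in $H^k_\loc$. Then $P(u_i)\to P(c)$ in $H^k_\loc$, and \eqref{e:weak} gives $P(c)\Delta^kv=0$. Also $|(I-P(c_i))v_i|\le C\eta_i^{1/2}|v_i|^2$, so $v=P(c)v$. Hence $\Delta^kv=0$ and $v$ is smooth.

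If $x_i\to x$ are marked at scales $\rho_i\to0$, even along a subsequence, then \eqref{e:star} gives $r^{-m}\nu(\overline{B_r(x)})+\theta_v(x,r)\ge1$. Since $\theta_v(x,r)\to0$, the density bound follows. Conversely, suppose that along a subsequence no point of $B_r(x)$ is marked at a scale at most $r$. By Lemmas \ref{l:morrey} and \ref{l:linear}, the $v_i$ are then bounded in $C^{k+1}$ near $x$, so $x\notin\supp\nu$. This proves the Claim.

\medskip
First choose a ball in the definition of $\eta_i$ on which $\theta_{u_i}\le2\eta_i$, and rescale it to $B_1(0)$. The origin is marked at a scale $\rho_i$ with $\eps_1\rho_i^n\le2\eta_i$, so $\nu\ne0$ by the Claim. Since $v$ is smooth, $\cE(x,r)\le C(v,x)r^{k+1}$ for small $r$. By \eqref{e:mono}, $\Theta(x,r)$ has a finite limit as $r\to0$, and this limit is positive on $\supp\nu$. We may therefore apply Lemma \ref{l:flat} at some point. After rescaling again, we may assume that $v_i$ is flat on $B_{10}$ with respect to a plane $L$.

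Let $Z_i$ be the compact set of points in $\overline{B^m_1}\times\overline{B^\perp_1}$ which are marked at a scale at most $1$. These scales tend to zero uniformly, because $\theta_{u_i}(x,\rho)\le C(e)\rho^{-n}\eta_i$. By the Claim, all limit points of $Z_i$ lie in $L$, and each point of $B^m_1\times\{0\}$ is a limit of points of $Z_i$.

Pick $y_i\in G_i$. By \eqref{e:good},
\begin{align}\label{e:smallslice}
\theta_{u_i}((y_i,z),r)\le C(e)\eta_i\qquad\text{for }|z|\le1\,,\ r\le1\,,
\end{align}
so for large $i$ the slice over $y_i$ misses $Z_i$. Let $(y_i',z_i)\in Z_i$ minimize $s_i=|y_i'-y_i|$. Then $s_i>0$, $s_i\to0$ and $z_i\to0$. This point is marked at a scale $\rho_i\to0$. By \eqref{e:smallslice},
\[
\eps_1\le(1+s_i/\rho_i)^nC(e)\eta_i\,,
\]
so $\rho_i/s_i\to0$.

Now blow up at $(y_i,z_i)$ at scale $s_i$. By \eqref{e:good} the Claim applies on $\R^n$, and by Lemma \ref{l:invariant} the new defect measure is invariant along $L$. Its support contains a point $(y',0)$ with $|y'|=1$, and therefore contains the origin. By the Claim there are points of $Z_i$ at distance $o(s_i)$ from $(y_i,z_i)$. This contradicts the definition of $s_i$.
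\end{proof}

\begin{proof}[Proof of Theorem \ref{t:eps}]
By (Q1) we may shrink the ball and assume that $u$ is smooth. Rescale to $B_1(0)$. For $x\in B_{1/4}$ we have $\theta_u(x,\frac12)\le2^n\eps_0<\eta_0$, so $x$ is not marked at any scale up to $\frac12$. Lemma \ref{l:morrey} gives $r_u(0)\ge\frac1{32}$, and Lemma \ref{l:linear} gives the estimates.
\end{proof}

In particular, after decreasing $c_0$, we have $r_u(x)\ge c_0r$ whenever $\theta_u(x,r)<\eps_0$. By \eqref{e:holder}, the singular set of an admissible map is closed and $\cH^m$-null. Its projection to any $m$-plane is therefore null. From now on we choose the sets $G_i$ so that the slices over them contain no singular point.

\section{Defect Measures and Bubbles}\label{s:defect}

Given admissible maps $u_i$ as in \eqref{e:defect}, we pass to a subsequence along which $r_{u_i}$ converges locally uniformly in $[0,\infty]$. Let $\Sigma$ be the zero set of the limit. The convergence is smooth off $\Sigma$, so $\supp\nu\subseteq\Sigma$. By Theorem \ref{t:eps},
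\begin{align}\label{e:lower}
r^{-m}\nu(\overline{B_r(x)})+\theta_u(x,r)\ge\eps_0\qquad\text{for }x\in\Sigma\text{ and }B_r(x)\Subset\Omega\,.
\end{align}
Together with \eqref{e:holder}, this shows that $\cH^m|_\Sigma$ is locally finite.

\begin{theorem}[Structure of the Defect Measure]\label{t:defect}
The set $\Sigma$ is $m$-rectifiable and $\nu=e(x)\cH^m|_\Sigma$. For $\cH^m$-a.e. $x\in\Sigma$ there are $r_i\to0$ such that $u_i(x+r_i\,\cdot)$ is flat with respect to $T_x\Sigma$, with density $e(x)$.
\end{theorem}

\subsection{Proof of Theorem \ref{t:defect}}

The main point is the following.

\medskip
\noindent{\bf Claim:} For $\nu$-a.e. $x$, the function $\Theta(x,r)$ has a finite limit as $r\to0$.

\medskip
For $k=1$ this is immediate from \eqref{e:mono}, so let $k\ge2$. Fix a closed ball $B\subseteq\Omega$ and a compactly supported $\tilde u\in H^k(\R^n)$ which equals $u$ near $B$. Let $r_0$ be small. Choose $M$ with $\nu(B)\le Mr_0^m$ and $\Theta(\cdot,r_0)\le M/2$ on $B$. For $x\in\Sigma\cap B$ define
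\[
s(x)=\inf\{s\in(0,r_0]:\ \Theta(x,r)\le M\text{ for all }r\in[s,r_0]\}\,.
\]
For $r\le r_0$ let $\nu_r$ be the restriction of $\nu$ to $\{x\in\Sigma\cap B:s(x)\le r\}$. By covering with balls centered in this set, $\nu_r(B_{2R})\le CMR^m$ for every ball with $R\ge r$. Hence $\omega_r(x')\equiv r^{-m}\nu_r(B_r(x'))$ satisfies
\[
\omega_r\le CM\,,\qquad R^{-n}\int_{B_R}\omega_r\le CM(r/R)^{2k}\quad\text{for }R\ge r\,.
\]
For $1\le j<k$ put $W_j=\int_0^{r_0}r^{j-k}\omega_r\frac{dr}r$, and fix $2<q<\frac{2k}{k-1}$. Since $2k/q>k-j$, Minkowski's inequality gives
\[
\Big(R^{-n}\int_{B_R}W_j^q\Big)^{1/q}\le CM\int_0^\infty r^{j-k}\min\{1,(r/R)^{2k/q}\}\frac{dr}r\le CMR^{j-k}\,.
\]
We have $|\nabla^j\tilde u|\le CI_{k-j}|\nabla^k\tilde u|$, and $W_j$ vanishes outside the $r_0$-neighborhood $V$ of $\Sigma\cap B$. By Fubini's theorem and (Q4),
\begin{align}\label{e:carleson}
\int_B\int_{s(x)}^{r_0}\cE(x,r)\frac{dr}r\,d\nu(x)=\sum_{j<k}\int|\nabla^ku||\nabla^ju|W_j\le CM\|\nabla^ku\|_{L^2(V)}\|\tilde u\|_{H^k}\,.
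\end{align}
If $s(x)>0$, then $\Theta(x,s(x))=M$, and by \eqref{e:mono} the inner integral is at least $cM$. So $\nu\{s>0\}\le C\|\nabla^ku\|_{L^2(V)}\|\tilde u\|_{H^k}$. This bound does not involve $M$, and it tends to $0$ with $r_0$ because $\Sigma$ is Lebesgue null. At $\nu$-a.e. point with $s(x)=0$ the inner integral in \eqref{e:carleson} is finite, and then \eqref{e:mono} shows that $\Theta(x,r)$ has a finite limit. This proves the Claim.

\medskip
By the Claim, $\nu$ has finite upper $m$-density $\nu$-a.e., so it vanishes on $\cH^m$-null sets. Thus $\theta_u(x,r)\to0$ at $\nu$-a.e. $x$, and by \eqref{e:lower} the limit of $\Theta$ is positive there. Lemma \ref{l:flat} now applies at $\nu$-a.e. point. In particular $\nu$ has an approximate tangent plane $\nu$-a.e., so $\nu=e\,\cH^m|_{\Sigma'}$ with $\Sigma'\subseteq\Sigma$ rectifiable \cite[Theorem 11.8]{Si}. At $\cH^m$-a.e. point of $\Sigma\setminus\Sigma'$ both terms in \eqref{e:lower} tend to zero. Hence $\cH^m(\Sigma\setminus\Sigma')=0$. \qed

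\subsection{Invariant Limits}

We regard maps on $L^\perp$ as maps on $\R^n$.

\begin{lemma}\label{l:bubbles}
There is $0<\eps_2<\eps_0$ such that the following hold.
\begin{enumerate}
\item A smooth polyharmonic map $b:L^\perp\to N$ is constant if $E[b]<\eps_2$. It is also constant if $\theta_b((0,z),|z|/2)\le\eps_2$ for all $z\ne0$.
\item Let $u_i$ be admissible on domains exhausting $\R^n$. Assume that $\limsup_i\theta_{u_i}(0,R)$ is bounded independently of $R$, and that $\nabla_Lu_i\to0$ in $H^{k-1}_\loc$. Then along a subsequence $u_i\rightharpoonup b$, where $b$ is a constant or a bubble, and
\[
\Sigma=L\times\{z_1,\dots,z_p\}\,,\qquad\nu=\sum_{a=1}^pe_a\cH^m|_{L+z_a}\,,\qquad e_a\ge\eps_2\,.
\]
Moreover $\Theta(0,r)\to c_\psi\big(E[b]+\sum e_a\big)$ as $r\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The Gagliardo--Nirenberg inequality gives $\int_{L^\perp}|\nabla^jb|^{2k/j}\le CE[b]$. If $E[b]$ is small, then $\theta_b<\eps_0$ on every ball by \eqref{e:holder}, and Theorem \ref{t:eps} shows that $b$ is constant.

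In the second case Theorem \ref{t:eps} gives $|\nabla^jb|\le C\eps_2^{1/2}|z|^{-j}$ for $j\le2k-1$. If $b$ is not constant, then $\max_j|\nabla^jb|^{1/j}$ attains its maximum at some $z_0$, and by scaling we may take this maximum to be $1$. Then $r_b\ge1$ everywhere, and Lemma \ref{l:linear} gives $c\le\int_{B^\perp_1(z_0)}\min\{1,C\eps_2|z|^{-2}\}\,dz$. This fails for $\eps_2$ small.

(2) By Lemma \ref{l:invariant} the limit is a map $b(z)$ and $\nu=\cH^m\times\nu'$. The bound on $\theta$ shows that $E[b]$ and $\nu'(L^\perp)$ are finite. By \eqref{e:holder} we have $\theta_b(x,r)\to0$ at every point. So \eqref{e:lower} shows that if $(y,z)\in\Sigma$, then $z$ is an atom of $\nu'$ of mass at least $\eps_2$. This gives the form of $\Sigma$ and $\nu$.

The map $b$ satisfies \eqref{e:weak} away from the points $z_a$. Rescaled cutoff functions at these points are bounded in $H^k\cap L^\infty(\R^{2k})$ and tend to zero weakly. Hence \eqref{e:weak} holds on all of $\R^{2k}$, and $b$ is smooth by (Q2). The last assertion follows by monotone convergence.
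\end{proof}

\section{$\delta$-Annular Regions}

We now come to the main estimate. The following is a version of the annular regions of \cite{NV1} in which the core is a Lipschitz graph. The functions $f$ and $t$ are those of Section \ref{ss:slices}.

\begin{definition}\label{d:annular}
Let $u$ be admissible on $B_{10}$. Given $0<s_0\le1$, $\rho:L\to(0,\infty)$ and $H:L\to L^\perp$, put $d(y,z)=|z-H(y)|$. We call
\[
\cA=\{(y,z):\ |y|<2\,,\ \rho(y)\le d(y,z)\le s_0\}
\]
a $\delta$-annular region with energy bound $\Lambda$ if:
\begin{enumerate}
\item[(a1)] $\Lip\rho\le\delta$, $\Lip H\le\delta^m$, and $|H|\le1$ on $B^m_2$.
\item[(a2)] For $x\in\cA$ we have $r_u(x)\ge d(x)/4$, and $d(x)|\nabla u|\le\delta$ on $B_{d(x)/4}(x)$.
\item[(a3)] $r^{-m}\int_{B^m_r(y)}f\le\Lambda\delta^{-m}$ for $|y|<2$ and $r\ge\rho(y)$.
\item[(a4)] $\int f\le\Lambda$ and $\int t\le\delta$.
\end{enumerate}
\end{definition}

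On $B^m_2\times B^\perp_2$ define
\[
g=\sum_{j=1}^kd^{2j-2k}|\nabla^ju|^2\,,\qquad g_L=d^{2-2k}|\nabla_Lu|^2\,.
\]
By \eqref{e:hardy} and (a4),
\begin{align}\label{e:total}
\int g\le C\Lambda\,,\qquad\int g_L\le C\delta\,.
\end{align}

The structure theorem says that the annular region carries almost none of this energy, and that $\Theta$ is almost constant across it along most slices.

\begin{theorem}[Structure of Annular Regions]\label{t:annular}
For $\eps,\Lambda>0$ there are $\delta>0$ and $R_1\ge1$ such that every $\delta$-annular region with energy bound $\Lambda$ satisfies
\begin{enumerate}
\item $\displaystyle\int_{\{|y|\le1,\ R_1\rho\le d\le s_0/R_1\}}g\le\eps$.
\item $\displaystyle\int_{B^m_1}\int_{\{R_1\rho(y)\le r\le s_0/R_1\}}\big|\partial_r\Theta((y,H(y)),r)\big|\,dr\,dy\le\eps$.
\end{enumerate}
\end{theorem}

The existence theorem provides annular regions which reach down to a scale where something nontrivial happens.

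\begin{theorem}[Existence of Annular Regions]\label{t:existence}
Let $u_i$ be a flat sequence of admissible maps with density $e$. There are $h_i:G_i\to L^\perp$ and $\lambda_i:G_i\to(0,\infty)$, tending to zero uniformly, such that:
\begin{enumerate}
\item For any $y_i\in G_i$, Lemma \ref{l:bubbles}.2 applies to the maps $u_i\big((y_i,h_i(y_i))+\lambda_i(y_i)\,\cdot\big)$. In each limit, either $b$ is nonconstant or $p\ge2$.
\item For each small $\delta>0$ there are $R_0$ and $s_0$ such that, for large $i$, the map $u_i$ has a $\delta$-annular region with energy bound $Ce$. It satisfies $\rho\le R_0\lambda_i$ and $|H-h_i|\le R_0\lambda_i$ on $G_i$.
\end{enumerate}
\end{theorem}

\subsection{The Logarithmic Mode}

We begin with two facts about functions on $\R^{2k}$. Recall that the fundamental solution $\Gamma$ of $\Delta^k$ is a multiple of $\log|z|$. Let $\mathbb M=\{\frac12\le|z|\le4\}$.

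\begin{lemma}\label{l:slice}
Let $K\ge24$ and let $v$ be smooth on $\mathbb A=\{K^{-1}\le|z|\le K\}$. Then
\[
\inf_{a\in\R^Q}\sum_{j=1}^k\int_{\mathbb M}|\nabla^j(v-a\log|z|)|^2\le CK^{-2}\int_{\mathbb A}|z|^{2-2k}|\nabla v|^2+C(K)\int_{\mathbb A}|\Delta^kv|^2\,.
\]
\end{lemma}
\begin{proof}
After subtracting $\Gamma*(1_{\mathbb A}\Delta^kv)$ we may assume that $\Delta^kv=0$. Let $c_-$ and $c_+$ be the averages of $v$ on $\{1\le K|z|\le4\}$ and on $\{K/4\le|z|\le K\}$. Using cutoffs, interpolate from $v$ to $c_-$ across $\{2\le K|z|\le3\}$, and from $v$ to $c_+$ across $\{K/3\le|z|\le K/2\}$. This gives a smooth map $\tilde v$ on $\R^{2k}$ with $\Delta^k\tilde v=F_-+F_+$, where $F_\pm$ are supported in the two transition annuli.

By interior estimates and the Poincar\'e inequality, $\|F_\pm\|_{L^1}^2\le C\int_{\mathbb A}|z|^{2-2k}|\nabla v|^2$. On $\mathbb M$ we have $v=c_++\Gamma*F_-+\Gamma*F_+$. The derivatives of order $1,\dots,k$ of $\Gamma*F_+$ and of $\Gamma*F_--\Gamma\int F_-$ are bounded there by $CK^{-1}\|F_\pm\|_{L^1}$.
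\end{proof}

Let $\zeta(z)=\psi(|z|/4)$ and $Z(z)=\zeta(z)z$. Consider the quadratic form
\[
\mathcal P(v)=\int_{\R^{2k}}|\nabla^kv|^2\dv Z-2\langle\nabla^kv,[\nabla^k,Z\cdot\nabla]v\rangle\,.
\]
The integrand vanishes where $\zeta\equiv1$. So $\mathcal P(v)$ depends only on $\nabla v,\dots,\nabla^kv$ on $\{2\le|z|\le4\}$.

\begin{lemma}\label{l:sign}
$\mathcal P(a\log|z|)=\gamma|a|^2$, where $\gamma=\int_{|z|=1}|\nabla^k\log|z||^2>0$.
\end{lemma}
\begin{proof}
Put $v=\log|z|$. There is a constant $\gamma'$ with $\int\langle\nabla^kv,\nabla^k\varphi\rangle=\gamma'\varphi(0)$ for all test functions $\varphi$. Choose $\varphi$ equal to $v$ on $\{s\le|z|\le1\}$, smoothed at scale $s$ and cut off at scale $1$. Then $\gamma\log(1/s)=\gamma'\log s+O(1)$, so $\gamma'=-\gamma$.

Since $Z\cdot\nabla v=\zeta$, the integrand of $\mathcal P(v)$ is $\dv(|\nabla^kv|^2Z)-2\langle\nabla^kv,\nabla^k\zeta\rangle$. Its integral over $\{2\le|z|\le4\}$ is $-\gamma+2\gamma$.
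\end{proof}

\subsection{The Estimate on a Long Tube}

In this subsection $(y,z)$ are orthonormal coordinates adapted to an arbitrary affine $m$-plane $\{z=0\}$. Put
\[
\hat g=\sum_{j=1}^k|z|^{2j-2k}|\nabla^ju|^2\,,\qquad\mathbb T_K=\{|y|\le K\,,\ K^{-1}\le|z|\le K\}\,.
\]

\begin{proposition}\label{p:local}
For $K\ge24$ there is $\delta_K>0$ such that the following holds. Let $u$ be stationary on $B^m_{2K}\times B^\perp_{2K}$. Assume that for each $x=(y,z)\in\mathbb T_K$ we have $r_u(x)\ge|z|/8$, and $|z||\nabla u|\le\delta_K$ on $B_{|z|/8}(x)$. Then
\begin{align*}
\int_{B^m_{K/2}\times\mathbb M}\hat g+\int_{B^m_{K/2}\times B_2^\perp}|\nabla^{k-1}\nabla_yu|^2\le\ &CK^{-2}\int_{\mathbb T_{2K}}\hat g+C(K)\int_{\mathbb T_{2K}}|\nabla_yu|^2\\
&+CK^{-2}\int_{B^m_K\times B^\perp_4}\Big(|z|^2|\nabla^ku|^2+\sum_{j<k}|\nabla^ju|^2\Big)\,.
\end{align*}
\end{proposition}

\begin{proof}
Let $\mathfrak E$ denote the sum of the first two terms on the right, allowing the constants to grow from line to line. By Lemma \ref{l:linear},
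\begin{align}\label{e:tang}
\sum_{j=1}^{2k}\int_{\mathbb T_K}|\nabla^{j-1}\nabla_yu|^2\le\mathfrak E\,.
\end{align}
The right side of \eqref{e:pde} is at least quadratic, so the same lemma gives $\int_{\mathbb T_K}|\Delta^ku|^2\le C(K)\delta_K^2\int_{\mathbb T_{2K}}\hat g$. Also $|\Delta_z^ku|\le|\Delta^ku|+C|\nabla^{2k-1}\nabla_yu|$. For $\delta_K$ small, Lemma \ref{l:slice} on each slice now gives
\begin{align}\label{e:nearlog}
\int_{B^m_K}\inf_a\sum_{j=1}^k\int_{\mathbb M}|\nabla_z^j(u-a\log|z|)|^2\,dz\,dy\le\mathfrak E\,.
\end{align}
Let $\varphi(y)=\psi(|y|/K)^{2k}$. By Lemma \ref{l:sign}, \eqref{e:nearlog} and \eqref{e:tang},
\begin{align}\label{e:P}
\int\varphi(y)\,\mathcal P(u(y,\cdot))\,dy\ge c\int_{B^m_K\times\mathbb M}\varphi\,\hat g-\mathfrak E\,.
\end{align}

Now apply \eqref{e:stat} with $X=\varphi(y)Z(z)$. This gives
\begin{align}\label{e:poh}
\int\varphi\Big(|\nabla^ku|^2\dv Z-2\langle\nabla^ku,[\nabla^k,Z\cdot\nabla]u\rangle\Big)=2\int\big\langle\nabla^ku,[\nabla^k,\varphi](Z\cdot\nabla u)\big\rangle\,.
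\end{align}
Write $|\nabla^ku|^2=\sum_l\binom kl|\nabla_y^l\nabla_z^{k-l}u|^2$. Since $\nabla_y$ commutes with $Z\cdot\nabla$, the left side of \eqref{e:poh} splits in the same way. The term $l=0$ is the left side of \eqref{e:P}.

On $\{|z|\le2\}$ we have $Z=z$, so the $l$-th integrand is $\big(2k-2(k-l)\big)\binom kl\varphi|\nabla_y^l\nabla_z^{k-l}u|^2$. These sum to $2k\varphi|\nabla^{k-1}\nabla_yu|^2$. On $\{2\le|z|\le4\}$ the terms with $l\ge1$ contribute at most $\mathfrak E$ in absolute value, by \eqref{e:tang}.

On the right side of \eqref{e:poh}, each term contains a derivative of $\varphi$. It is therefore paired with a component of $\nabla^ku$ which has a tangential index. As $|\nabla^l\varphi|\le CK^{-1}\varphi^{1/2}$ for $1\le l\le k$, the right side is at most
\[
CK^{-1}\int_{B^m_K\times B^\perp_4}\varphi^{1/2}|\nabla^{k-1}\nabla_yu|\Big(|z||\nabla^ku|+\sum_{j<k}|\nabla^ju|\Big)\,.
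\]
Apply Young's inequality. The resulting tangential term is absorbed on $\{|z|\le2\}$ and is bounded by \eqref{e:tang} on the rest.
\end{proof}

\subsection{Proof of Theorem \ref{t:annular}}

Let $K\ge24$, and put $R_2=100K$ and $R_1=KR_2$. We will choose $K$ first and then $\delta$. Throughout, $\delta$ is small in terms of $K$. Define
\[
\cS=\{(y,r):\ |y|<\tfrac74\,,\ R_2\rho(y)\le r\le s_0/R_2\}\,,\qquad d\mu=(Kr)^{-m}\,dy\,\frac{dr}r\,.
\]
For $(y,r)\in\cS$, condition (a1) gives $\rho\le2r/R_2$ on $B^m_{8Kr}(y)$. Let $\ell=\ell_{y,r}$ be the affine map closest to $H$ in $L^2(B^m_{8Kr}(y))$, and let $\Pi=\Pi_{y,r}$ be its graph. Then $|\nabla\ell|\le C\delta^m$, and $|H-\ell|\le C\delta^mKr$ on this ball. Put $D=B^m_{3Kr}(y)$ and
\[
\beta(y,r)=r^{-2}\int_D|H-\ell|^2\big(f+\Lambda\delta^{-m}\big)\,.
\]

\medskip
\noindent{\bf Claim:} $\int_\cS\beta\,d\mu\le C(K)\Lambda\delta$.

\medskip
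Since $H-\ell$ is $C\delta^m$-Lipschitz, for $y'\in D$ we have
\[
|H-\ell|^2(y')\le C\rho(y')^{-m}\int_{B^m_{\rho(y')/2}(y')}|H-\ell|^2+C\delta^{2m}\rho(y')^2\,.
\]
If $|y''-y'|\le\rho(y')/2$, then $\rho(y'')$ is comparable to $\rho(y')$ and $|y''-y'|\le\rho(y'')$. Multiply by $f(y')$, integrate, and use (a3) at $y''$. This gives
\[
\beta(y,r)\le C\Lambda\delta^{-m}r^{-2}\int_{B^m_{8Kr}(y)}|H-\ell|^2+C\delta^{2m}\int_D(\rho/r)^2f\,.
\]
Apply (Q3) to a cutoff of $H-H(0)$. The first term then has $\mu$-integral at most $C(K)\Lambda\delta^{-m}\delta^{2m}$. Since $\rho\le r$ on $D$, the second has $\mu$-integral at most $C\Lambda\delta^{2m}$. This proves the Claim.

\medskip
We apply Proposition \ref{p:local} at scale $r$ to the plane $\Pi$, centered at $(y,\ell(y))$. On the rescaled set $\mathbb T_{2K}$, the ratio of $d$ to the distance from $\Pi$ lies in $[\frac34,\frac54]$. Hence the rescaled $\mathbb T_K$ lies in $\cA$, and (a2) gives the hypotheses. We also have
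\[
|\nabla_\Pi u|\le C|\nabla_Lu|+C\delta|\nabla u|\,,\qquad\dist(\cdot,\Pi)\le d+|H-\ell|\,,
\]
and $r^{2j-2k}|\nabla^ju|^2\le C(d/r)^2g$ when $j<k$ and $d\le5r$. Writing $(y',z')$ for the variable of integration, we obtain
\begin{align}\label{e:step}
&\int_{\{|y'-y|<Kr/4,\ r\le d\le2r\}}g\ +\int_{\{|y'-y|<Kr/3,\ d\le3r/2\}}|\nabla^{k-1}\nabla_\Pi u|^2\\
&\quad\le\int_{\{y'\in D,\ r/(3K)\le d\le3Kr\}}\Big(CK^{-2}g+C(K)(g_L+\delta^2g)\Big)+CK^{-2}\int_{\{y'\in D,\ d\le5r\}}\frac{d^2}{r^2}\,g+C\beta(y,r)\,.\notag
\end{align}

Now integrate over $\cS$ against $\mu$. By Fubini's theorem, a given point receives weight at most $C\log K$ in the first integral on the right, and at most $C$ in the second. By \eqref{e:total} and the Claim, the $\mu$-integral of the left side of \eqref{e:step} is at most
\[
\eps'\equiv C\Lambda K^{-2}\log K+C(K,\Lambda)\delta\,.
\]
Let $\cN=\{(y',z'):|y'|\le\frac32,\ 4R_2\rho(y')\le d\le s_0/R_2\}$. For a point of $\cN$, all pairs $(y,r)$ with $d/2\le r\le d$ and $|y-y'|<Kr/4$ lie in $\cS$. Therefore
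\begin{align}\label{e:neck}
\int_\cN g\le C\eps'\,.
\end{align}

We turn to the variation of $\Theta$. Let $\cT=\{(y',r):|y'|\le1,\ R_1\rho(y')\le r\le s_0/R_1\}$. Fix $(y',r)\in\cT$ and put $x'=(y',H(y'))$. For every $y\in B^m_{Kr/4}(y')$ we have $(y,r)\in\cS$, and $B_r(x')$ lies in the domain of the second integral in \eqref{e:step}.

In \eqref{e:radial}, split the radial vector into its components along and normal to $\Pi=\Pi_{y,r}$. On $B_r(x')$ we have $r^{j-k}|\nabla^ku||\nabla^ju|\le C(d/r)g$ for $j<k$, and $(d/r)^2|\nabla^ku|^2\le C(d/r)g$. So \eqref{e:mono} gives
\begin{align*}
|r\partial_r\Theta(x',r)|\le Cr^{-m}\int_{B_r(x')}\Big(|\nabla^{k-1}\nabla_\Pi u|^2+\frac{|H-\ell|^2(y'')+|H-\ell|^2(y')}{r^2}|\nabla^ku|^2+\frac dr\,g\Big)dy''dz''\,.
\end{align*}
Average this over $y\in B^m_{Kr/4}(y')$, and integrate over $\cT$ against $dy'\,dr/r$. The first term contributes at most $C\eps'$, by the integrated form of \eqref{e:step}. The second contributes at most $C\int_\cS\beta\,d\mu$, where for the part containing $|H-\ell|^2(y')$ we use (a3).

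In the third term, a point $(y'',z'')$ occurs only for $r\ge d/2$ and $r\ge R_1\rho(y'')/2$. Its total weight is therefore at most $C\min\{1,d/(R_1\rho(y''))\}$. If it occurs and does not lie in $\cN$, then $d<4R_2\rho(y'')$, and its weight is at most $C/K$. By \eqref{e:neck} and \eqref{e:total}, the third term contributes at most $C\eps'+C\Lambda/K$.

Both quantities in the theorem are thus bounded by $C\Lambda/K+C(K,\Lambda)\delta$. Choose $K$ large and then $\delta$ small. \qed

\subsection{Proof of Theorem \ref{t:existence}}

We often omit the index $i$. For $y\in G$ let $h(y)$ be a minimum point of $r_u(y,\cdot)$ on $\overline{B^\perp_1}$. Define
\[
\lambda(y)=\max\Big(\{r_u(y,h(y))\}\cup\big\{|z-h(y)|:\ |z|\le1\,,\ z\ne h(y)\,,\ \theta_u\big((y,z),\tfrac12|z-h(y)|\big)\ge\eps_2\big\}\Big)\,.
\]
The set $G\times\overline{B^\perp_1}$ is compact and contains no singular point. So the maximum exists and $\inf_G\lambda>0$.

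By Theorem \ref{t:eps}, all derivatives of $u_i$ tend to zero locally uniformly off $L$. On the other hand $r_{u_i}\to0$ on $L$. Hence $h_i$ and $\lambda_i$ tend to zero uniformly. By \eqref{e:good}, Lemma \ref{l:bubbles}.2 applies to every blow up at points $(y_i,h_i(y_i))$ with $y_i\in G_i$, at any scales tending to zero.

\medskip
To prove (1), consider a limit at the scales $\lambda_i(y_i)$ in which $b$ is constant. If $\Sigma$ were empty, the convergence would be smooth on $\R^n$. Then the rescaled $r_{u_i}(0)$ would tend to infinity, and $\theta_{u_i}$ would tend to zero on every ball. This contradicts the definition of $\lambda$. So some line $L+z_a$ lies in $\Sigma$. Since $h$ minimizes the regularity scale on the slice, it follows that $0\in\Sigma$.

In particular $\lambda_i>r_{u_i}(y_i,h_i(y_i))$ for large $i$. So after rescaling there are $z_i$ with $|z_i|=1$ and $\theta_{u_i}((0,z_i),\frac12)\ge\eps_2$. As $b$ is constant, $\nu$ must charge $\{|z|\ge\frac12\}$. Thus $p\ge2$.

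\medskip
For (2) we first show that the maps are almost trivial above the scale $\lambda$.

\medskip
\noindent{\bf Claim:} For each $\delta'>0$ there is $R\ge2$ such that the following holds for $i\ge R$. Let $y\in G$ and $x'=(y',z')$, and put $r=|z'-h(y)|$. If $R\lambda(y)\le r\le1/R$ and $|y'-y|\le r/\delta'$, then $r_u(x')\ge r/2$ and $r|\nabla u|\le\delta'$ on $B_{r/2}(x')$.

\medskip
If not, there are counterexamples with $i\to\infty$, $r\to0$ and $r/\lambda(y)\to\infty$. Blow up at $(y,h(y))$ at scale $r$. By the definition of $\lambda$, for each $z\ne0$ we eventually have $\theta((0,z),|z|/2)<\eps_2$. Therefore $\Sigma\subseteq L$, and $b$ is constant by Lemma \ref{l:bubbles}.1. The rescaled maps converge smoothly to a constant off $L$, which is a contradiction. This proves the Claim.

\medskip
For large $i$ it follows that
\begin{align}\label{e:lip}
|h(y)-h(y')|\le\delta'|y-y'|+R\lambda(y)+R\lambda(y')\qquad\text{for }y,y'\in G\,.
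\end{align}
Indeed, otherwise the Claim applies at $x'=(y',h(y'))$ and gives $r_u(x')>\lambda(y')$.

Let $C_1=8\sqrt{2k}$ and $\delta'=\delta^m/C_1$. Define $\rho$ and the components of $H$ by
\[
\rho(y)=\inf_{y'\in G}\big(C_1R\lambda(y')+\delta|y-y'|\big)\,,\qquad H^a(y)=\inf_{y'\in G}\big(h^a(y')+R\lambda(y')+\delta'|y-y'|\big)\,,
\]
and put $s_0=1/(2R)$. By \eqref{e:lip},
\[
|H(y)-h(y')|\le\sqrt{2k}\,\big(R\lambda(y')+\delta'|y-y'|\big)\qquad\text{for all }y\in L\,,\ y'\in G\,.
\]
For large $i$ this gives (a1), as well as the bounds on $G$ with $R_0=C_1R$. Condition (a4) holds for large $i$ by flatness.

Given $y$, choose $y'\in G$ with $C_1R\lambda(y')+\delta|y-y'|\le2\rho(y)$. Then $|H(y)-h(y')|\le\rho(y)/4$. If $x=(y,z)\in\cA$, then $r=|z-h(y')|$ lies in $[d(x)/2,3d(x)/2]$. Hence $R\lambda(y')\le r\le1/R$ and $|y-y'|\le4r/\delta\le r/\delta'$, and the Claim gives (a2). Finally, for $r\ge\rho(y)$ we have $B^m_r(y)\subseteq B^m_{3r/\delta}(y')$. The bound on the maximal function of $f$ at $y'$ gives (a3). \qed

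\section{Proof of the Energy Identity}

The two theorems of the previous section produce one level of the bubble tree with no loss of energy.

\begin{proposition}\label{p:tree}
Let $u_i$ be a flat sequence of admissible maps with density $e$. Along a subsequence there are $x_i\in B_1$ and $\lambda_i\to0$ such that $u_i(x_i+\lambda_i\,\cdot)$ converges as in Lemma \ref{l:bubbles}.2, with
\begin{align}\label{e:level}
e=E[b]+\sum_{a=1}^pe_a\,,
\end{align}
and either $b$ is nonconstant or $p\ge2$.
\end{proposition}

\begin{proof}
Choose $\sigma_l>0$ with $\sum_l\sigma_l<\frac12|B^m_{1/2}|$. For each $l$, Theorem \ref{t:annular} with $\eps=\sigma_l^2$ and $\Lambda=Ce$ gives $\delta$ and $R_1$, and we may take $\delta$ as small as we like. Theorem \ref{t:existence} then gives $R_0$, $s_0$ and $\delta$-annular regions for all $i\ge i_l$. These data depend on $l$, while $h_i$ and $\lambda_i$ do not.

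For $i\ge i_l$, the inner integral in Theorem \ref{t:annular}.2 exceeds $\sigma_l$ only on a set of $y$ of measure at most $\sigma_l$. So we can choose $y_i\in G_i$ outside these sets for all $l$ with $i_l\le i$. Put $x_i=(y_i,h_i(y_i))$ and $\lambda_i=\lambda_i(y_i)$, and pass to a limit as in Theorem \ref{t:existence}.1. Let $\Theta_i$ denote the normalized energy of $u_i$, and $\Theta_\infty$ that of the limit.

Fix $l$ and $T\ge R_0R_1$, and put $x_i'=(y_i,H_i(y_i))$. For large $i$,
\[
\big|\Theta_i(x_i',T\lambda_i)-\Theta_i(x_i',s_0/R_1)\big|\le\sigma_l\,.
\]
Since $H_i(y_i)\to0$ and the sequence is flat, $\Theta_i(x_i',s_0/R_1)\to c_\psi e$. Next, $|x_i-x_i'|\le R_0\lambda_i$, and by \eqref{e:good} we have $|\nabla_x\Theta_i(x,r)|\le Ce/r$ on the slice over $y_i$. Hence
\[
\big|\Theta_i(x_i,T\lambda_i)-\Theta_i(x_i',T\lambda_i)\big|\le CeR_0/T\,.
\]
Letting $i\to\infty$ gives $|\Theta_\infty(0,T)-c_\psi e|\le\sigma_l+CeR_0/T$. Now let $T\to\infty$ and then $l\to\infty$. By Lemma \ref{l:bubbles}.2 we obtain \eqref{e:level}.
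\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Part (1) and the rectifiability of $\Sigma$ were proved in Section \ref{s:defect}. By Theorem \ref{t:defect}, it remains to show that the density $e$ of a flat sequence of admissible maps is a sum of energies of distinct bubbles obtained by blowing up that sequence. We argue by induction on the integer part of $e/\eps_2$.

Apply Proposition \ref{p:tree}. If $p=0$, then $b$ is a bubble and $e=E[b]$. Otherwise, Lemma \ref{l:bubbles} and the alternative in the proposition give $\eps_2\le e_a\le e-\eps_2$ for every $a$. The map $b$ is smooth. So if $\kappa_i\to0$ slowly enough, the maps
\[
u_i\big(x_i+\lambda_i(0,z_a)+\lambda_i\kappa_i\,\cdot\big)
\]
form a flat sequence with density $e_a$. By induction, and after passing to further subsequences, each $e_a$ is a sum of energies of distinct bubbles.

These bubbles have scales $o(\lambda_i)$, and their centers lie within $o(\lambda_i)$ of $x_i+\lambda_i(0,z_a)$. They are therefore distinct from $b$, and from those belonging to other values of $a$. Together with $b$, if it is nonconstant, they give the required collection by \eqref{e:level}. Each has energy at least $\eps_2$, so there are at most $e/\eps_2$ of them.
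\end{proof}

\end{document}
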